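# The asymptotic Pythagoras number of real forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(n,2d)$ be the least number of squares needed to write every sum of squares of degree $2d$ in $n$ real variables. Choi, Lam and Reznick proved in 1995 that $p(n,2d)<\sqrt{2N_{2d}}$, where $N_{2d}$ is the dimension of the space of forms of degree $2d$. We prove that this bound is asymptotically sharp: $p(n,2d)=(1-O(1/n))\sqrt{2N_{2d}}$, uniformly in $d$. We also prove that $p(n,2d)=\Theta(d^{(n-1)/2})$ for every fixed $n\ge4$. The latter was known only conditionally on a conjecture of Iarrobino and Kanev about ideals of general points. We prove that conjecture outside a short range of numbers of points, for all but finitely many $(n,d)$.

## 1. Introduction

Put $N_i=\binom{n-1+i}{i}$. The *Pythagoras number* $p=p(n,2d)$ is the least integer such that every sum of squares of forms of degree $d$ in $\mathbb R[x_1,\dots,x_n]$ is a sum of $p$ such squares. Its study goes back to Hilbert's theorem $p(3,4)=3$.

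### Previous results

Choi, Lam and Reznick [CLR] proved
$$\binom{p+1}{2}\le N_{2d}\le pN_d-\binom p2. \tag{1}$$
In particular $p<\sqrt{2N_{2d}}$. For fixed $d$ and $n\to\infty$, the two bounds on $p$ in (1) have order $n^d$ but different constants. For quartics they are about $0.092\,n^2$ and $0.289\,n^2$, and the ratio of the constants grows exponentially with $d$. For fixed $n$, the lower bound in (1) stays bounded as $d\to\infty$.

The ternary case is now settled. Scheiderer [S] proved $p(3,2d)\ge d+1$, with equality for $d=3$. Equality was proved for $d=4,5,6$ by Blekherman, Dunbar and Sinn [BDS], and for all $d$ by Zhu, Cui, Wei, Zou and Nie [Z+].

For fixed $n\ge4$ and large $d$, the best unconditional lower bound I know of is $p(n,2d)\ge p(3,2d)=d+1$. Scheiderer [S, §3] obtained
$$p(n,2d)\ge (c_n-o(1))\,d^{(n-1)/2},\qquad c_n=\sqrt{\frac{2^n-2n}{(n-1)!}},$$
*assuming* the following conjecture ([IK, Conj. 3.25], as stated in [S]).

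**Conjecture (Iarrobino–Kanev).** Let $Z$ be a set of $s$ general points of $\mathbb P^{n-1}$, with $N_{d-1}\le s<N_d$, and let $t=N_d-s$. Apart from three exceptions with $d=2$, the multiplication map $\operatorname{Sym}^2I(Z)_d\to\mathbb C[x]_{2d}$ has rank $\min\{\binom{t+1}2,\;N_{2d}-ns\}$.

As recorded in [S], the conjecture is known for $n=3$, for $t\le n$, and in small cases by computer.

### New results

Put
$$T=\sqrt{2(N_{2d}-nN_d)}.$$
The radicand is positive for all but finitely many pairs with $n\ge4$, $d\ge2$ (Lemma 8).

**Theorem 1.** For all but finitely many pairs $(n,d)$ with $n\ge4$ and $d\ge2$,
$$p(n,2d)\ \ge\ \sqrt{\tfrac{n-2}{n-1}}\;T-3n .$$

**Corollary 2.**

(a) There is an absolute constant $C$ such that for all $n\ge4$ and $d\ge2$,
$$\Big(1-\frac Cn\Big)\sqrt{2N_{2d}}\ \le\ p(n,2d)\ <\ \sqrt{2N_{2d}} .$$
In particular, for fixed $d$ we have $p(n,2d)\sim\sqrt{2/(2d)!}\;n^d$. For example, $p(n,4)\sim n^2/\sqrt{12}$.

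(b) For fixed $n\ge4$ we have $p(n,2d)=\Theta(d^{(n-1)/2})$, and
$$\liminf_{d\to\infty}\frac{p(n,2d)}{d^{(n-1)/2}}\ \ge\ \sqrt{\tfrac{n-2}{n-1}}\;c_n .$$

These results follow from a theorem on general points.

**Theorem 3.** For all but finitely many pairs $(n,d)$ with $n\ge4$ and $d\ge2$, the following holds. Let $Z$ consist of $s\le N_d$ general points of $\mathbb P^{n-1}$, and let $t=N_d-s$.

(a) If $t\le\sqrt{\frac{n-2}{n-1}}\,T-3n$, then $\operatorname{Sym}^2I(Z)_d\to\mathbb C[x]_{2d}$ is injective.

(b) If $t\ge\frac{n-1}{n-2}\,T+12n$, then this map has rank $N_{2d}-ns$.

In both cases the rank is the conjectured one. Only $O(T/n+n)$ values of $s$ are left out. Their proportion of the range $N_{d-1}\le s<N_d$ tends to $0$ as $n+d\to\infty$. We do not prove the conjecture for these remaining values, and we do not determine the exact leading constant of $p(n,2d)$ for fixed $n$.

### Method and credit

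The passage from Theorem 3(a) to Theorem 1 is Scheiderer's.

Theorem 3 is related to the work of Gesmundo, Kayser and Telen [GKT] on the *chopped ideal* generated by $I(Z)_d$. In [GKT, §3.3] they exclude an unexpected syzygy by attaching to it a canonical object, whose existence contradicts the permutation symmetry of general points. We also use this symmetry, in studying quadratic relations among the generators.

We delete points one at a time and follow the growth of the space of relations. If it grows slowly, certain canonical quotient spaces are small. Permutation symmetry then makes these quotients independent of the points, so they form a homogeneous vector bundle of small rank. Representation theory leaves only one such bundle, and this forces the multiplication map to have the expected rank.

Lemma 5 is modelled on the stationarity lemma of Taveira Blomenhofer and Casarotti [BC], which extends arguments of Ådlandsvik and Nenashev. The gluing in Section 4 follows the usual pattern of descent by a cocycle.

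## 2. Set-up

We work over $\mathbb C$, with $n\ge4$ and $d\ge2$. Put $S=\mathbb C[x_1,\dots,x_n]$, $X=\mathbb P^{n-1}$ and $G=\mathrm{GL}_n$. The group $G$ acts transitively on
$$\Omega=\{(y,x)\in X\times X: y\ne x\}.$$
For a tuple $Z$ of points, $Z\cup z$ and $Z-z$ denote adding and deleting a point.

"General" means lying in a suitable dense Zariski open set. The spaces defined in this section depend $G$-equivariantly on the points and do not depend on the order of $Z$. They are obtained by taking kernels, images and spans, so they form algebraic vector bundles over $G$-invariant dense open sets. We may therefore fix any $(y,x)\in\Omega$ and take the remaining points general. All our conditions are constructible, so general points may be chosen successively or simultaneously.

**Lemma 4 (exchange).** Suppose objects $A(Y)$ and $B(Y')$ are attached to general tuples of sizes $l$ and $l+1$. Suppose that $B$ does not depend on the order of the tuple, and that $B(Y\cup z)=A(Y)$ for general $(Y,z)$. Then $A$ and $B$ are constant on general tuples.

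*Proof.* If $Y_2$ is obtained from $Y_1$ by replacing one entry with a new general point, then $A(Y_1)=B(Y_1\cup Y_2)=A(Y_2)$. A general pair of $l$-tuples is joined by $l$ such replacements. ∎

For general $Z$ with $|Z|\le N_d$, the space $V_Z=I(Z)_d$ has dimension $N_d-|Z|$. Identify $\operatorname{Sym}^2S_d$ with the symmetric forms $Q(y,x)$ of bidegree $(d,d)$. Then
$$\operatorname{Sym}^2V_Z=\{Q: Q(z,\cdot)=0\text{ for all }z\in Z\},$$
and multiplication is the map $Q\mapsto Q(x,x)$. Let $K_Z$ be its kernel on $\operatorname{Sym}^2V_Z$, and let $V_Z^2$ be its image.

Since $d\ge2$, we have $K_\emptyset\neq0$. Let $\sigma$ be the largest size of a general $Z$ with $K_Z\ne0$, and put
$$t_0=N_d-\sigma .$$
Multiplication is injective exactly when $\dim V_Z<t_0$. In particular,
$$\binom{t_0}2\le N_{2d},\qquad\text{so}\qquad t_0\le\sqrt{2N_{2d}}+1. \tag{2}$$
Our main task is to bound $t_0$ from below.

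We say that $Z$ has *depth* $j$ if $|Z|=\sigma-j$, where $0\le j\le\sigma$. Then $\dim V_Z=t_0+j$. For general $Z$ of depth $j$, define
$$R_Z=\operatorname{span}\{K_{Z\cup Y}: Y\text{ general},\ |Y|=j\}\subseteq K_Z,$$
$$M_Z(y)=\{Q(y,\cdot):Q\in R_Z\}\subseteq V_Z .$$
The span is unchanged if $Y$ is restricted to a smaller dense open set. Consequently, for each $0\le l\le j$,
$$R_Z=\operatorname{span}\{R_{Z\cup Y}: Y\text{ general},\ |Y|=l\}. \tag{3}$$

Let $w(j)\ge1$ be the dimension of $M_Z(y)$ for general $y$. For $j\ge1$ and general $(y,x)$, put
$$E_Z(y,x)=R_Z\Big/\Big(R_{Z\cup x}+\{Q\in R_Z:Q(y,\cdot)=0\}\Big)\ \cong\ M_Z(y)/M_{Z\cup x}(y).$$
Its dimension is
$$e(j)=w(j)-w(j-1).$$
Evaluation $Q\mapsto Q(y,x)$ induces a nonzero functional on $E_Z(y,x)$, so $e(j)\ge1$.

For $j\ge2$, the inclusion $R_{Z\cup z}\subseteq R_Z$ induces a *transition map*
$$E_{Z\cup z}(y,x)\longrightarrow E_Z(y,x).$$

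## 3. Once the increments are small, they cannot increase

**Lemma 5.** Suppose $j\ge2$ and $e(j)\le j$. Then for general $Z$ of any depth $j'\ge j$, and general $z,y,x$, the transition map is surjective. In particular, $e(j)\ge e(j+1)\ge\cdots$.

*Proof.* Fix general $(Z,y,x)$ with $Z$ of depth $j'$, and write $E=E_Z(y,x)$. For general $Y$ of size $l\le j'$, let $I_Y$ be the image of $R_{Z\cup Y}$ in $E$, and let $i_l=\dim I_Y$. By (3), the spaces $I_Y$ with $|Y|=l$ span $E$. Hence
$$e(j')=i_0\ge i_1\ge\dots\ge i_{j'}\ge1 .$$

Suppose $i_l=i_{l+1}$ for some $l<j'$. Then $I_{Y\cup z}=I_Y$ for $|Y|=l$. By Lemma 4 this subspace is independent of $(Y,z)$, so it equals $E$. It is contained in $I_z$, so $I_z=E$. This is the required surjectivity.

It remains to find such an $l$. For $j'=j$, one exists because $e(j)\le j$. For $j'>j$, induction shows that $R_{Z\cup z\cup z'}$ surjects onto $E_{Z\cup z}(y,x)$. Therefore $i_2=i_1$. ∎

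## 4. Small constant increments

Let $J_\mu(y)\subseteq S_d$ be the space of forms vanishing to order at least $\mu$ at $y$. For $0\le\mu\le d$ it has codimension $N_{\mu-1}$, where $N_{-1}=0$.

**Proposition 6.** Let $N_{d-1}\le s\le\sigma-3$. Suppose that the general transition maps $E_{Z\cup z}\to E_Z$ are isomorphisms for $|Z|=s$ and for $|Z|=s+1$. Suppose also that the common dimension $e$ of these spaces is at most $n-2$.

Then $e=1$, and there is an integer $0\le\mu\le d$ with the following properties, for general $y$ and general $Z^+$ of size $s+1$:

1. $Z^+$ imposes independent conditions on $J_\mu(y)$;
2. $M_{Z^+}(y)=V_{Z^+}\cap J_\mu(y)$;
3. $J_\mu(y)=\sum_{z\in Z^+}M_{Z^+-z}(y)$.

*Proof.* **Step 1: the spaces $E_Z$ can be identified with each other.**

Fix $\omega_0\in\Omega$ and write $E_Z=E_Z(\omega_0)$. For general $Z\subseteq Y$ with $s\le|Z|\le|Y|\le s+2$, inclusion induces isomorphisms $\alpha_{Y,Z}:E_Y\to E_Z$. They are compatible with composition.

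If an $s$-tuple $Z'$ arises from $Z$ by replacing one entry, associate to this replacement the isomorphism
$$\alpha_{Z\cup Z',Z'}\circ\alpha_{Z\cup Z',Z}^{-1}:E_Z\to E_{Z'} .$$
Consider a chain of replacements from $Z$ to $Z''$ that stays inside one general set $Y$ with $|Y|\le s+2$. Its composite is $\alpha_{Y,Z''}\alpha_{Y,Z}^{-1}$, which depends only on the endpoints. This has three consequences.

- Replacements in different positions commute.
- Two successive replacements in the same position compose to the direct replacement.
- The chain $(z_1,z_2)\to(a,z_2)\to(a,z_1)\to(z_2,z_1)$, in any two positions, induces the identity.

Fix a general $s$-tuple $Z^0$ and put $F=E_{Z^0}$. For general $Z$ of size $s$, define $\tau_Z:E_Z\to F$ by replacing the entries of $Z$, one at a time, with those of $Z^0$. This isomorphism depends rationally on $Z$.

By the first two consequences, $\tau$ is compatible with every general replacement. By the third, $\tau_Z$ does not depend on the order of $Z$. Hence, for general $Z^+$ of size $s+1$, the isomorphism
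$$\tau_{Z^+}:=\tau_{Z^+-z}\circ\alpha_{Z^+,Z^+-z} \tag{4}$$
does not depend on the choice of $z\in Z^+$.

**Step 2: they form a homogeneous bundle.**

Let $H\subset G$ be the stabilizer of $\omega_0$. Each $h\in H$ maps $E_Z$ to $E_{hZ}$, compatibly with the transition maps. Put
$$\rho_Z(h)=\tau_{hZ}\circ h\circ\tau_Z^{-1}\in\mathrm{GL}(F).$$
By (4), $\rho_{Z\cup z}(h)=\rho_Z(h)$. By Lemma 4, $\rho(h)=\rho_Z(h)$ is independent of the general tuple $Z$.

The formula now shows that $\rho$ is a homomorphism. It is regular near any $h_0\in H$: choose $Z$ so that $Z$ and $h_0Z$ both lie in the open set where $\tau$ is a regular isomorphism. Thus $F$ is an algebraic representation of $H$.

Let $\mathcal E=G\times_HF$ be the associated bundle on $\Omega=G/H$. Translating $\tau$ by $G$ gives isomorphisms
$$\tau_Z(\omega):E_Z(\omega)\to\mathcal E_\omega\qquad(|Z|=s\text{ or }s+1)$$
for general $(Z,\omega)$. They are well defined by the definition of $\rho$. They are rational in $(Z,\omega)$, are $G$-equivariant, and satisfy (4).

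Evaluation $Q\mapsto Q(y,x)$ commutes with the transition maps. By Lemma 4 it therefore induces a $G$-equivariant surjection $\mathcal E\to\mathcal O(d,d)$.

We have
$$H\cong\big((\mathbb C^*)^2\times\mathrm{GL}_{n-2}\big)\ltimes\operatorname{Hom}(\mathbb C^{n-2},\mathbb C^2).$$
A nontrivial irreducible representation of $\mathrm{SL}_{n-2}$ has dimension at least $n-2$. The module $F$ has dimension at most $n-2$ and has a one-dimensional quotient. So $\mathrm{SL}_{n-2}$ acts trivially on it.

Since $n-2\ge2$, the normal subgroup of $H$ generated by $\mathrm{SL}_{n-2}$ contains $\operatorname{Hom}(\mathbb C^{n-2},\mathbb C^2)$. Thus $H$ acts through a three-dimensional torus, and $F$ is a sum of characters. Writing $\det=\bigwedge^nS_1$, we obtain
$$\mathcal E=\bigoplus_{i=1}^e\mathcal O(a_i,b_i)\otimes{\det}^{c_i}. \tag{5}$$
We choose the splitting so that evaluation is the projection onto the first summand. In particular $(a_1,b_1,c_1)=(d,d,0)$.

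**Step 3: relations give regular sections.**

For $Q\in R_Z$, with $|Z|=s$ or $s+1$, define a rational section of $\mathcal E$ by
$$\varphi_Z(Q)(\omega)=\tau_Z(\omega)[Q].$$
By (4), $\varphi_{Z\cup z}$ is the restriction of $\varphi_Z$. Also $\varphi_{gZ}(gQ)=g\varphi_Z(Q)$ for $g\in G$.

Let $\Pi_Z$ be the finite set of prime divisors of $\Omega$ along which some $\varphi_Z(Q)$ has a pole. Take $|Z|=s$. Clearly $\Pi_{Z\cup z}\subseteq\Pi_Z$. For each divisor in $\Pi_Z$, the elements of $R_Z$ with no pole along it form a proper subspace. By (3), this subspace does not contain $R_{Z\cup z}$ for general $z$. So $\Pi_{Z\cup z}=\Pi_Z$.

By Lemma 4, $\Pi_Z$ is independent of $Z$, and it is therefore $G$-invariant. As $G$ is transitive on $\Omega$, it is empty. So the sections are regular on $\Omega$. The diagonal has codimension at least two in $X\times X$, so the $i$-th component of $\varphi_Z(Q)$ lies in $S_{a_i}\otimes S_{b_i}\otimes\det^{c_i}$.

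Let $|Z^+|=s+1$, $Q\in R_{Z^+}$ and $z\in Z^+$. The class of $Q$ is zero both in $E_{Z^+-z}(y,z)$ and in $E_{Z^+-z}(z,x)$. Hence $\varphi_{Z^+}(Q)$ vanishes on $X\times Z^+$ and on $Z^+\times X$.

Each component is nonzero for some $Q$, because $\tau_{Z^+}(\omega)$ is surjective. No nonzero form of degree less than $d$ vanishes on $Z^+$, because $s\ge N_{d-1}$. Finally, scalar matrices fix $Z^+$, so they act with the same weight on $Q$ and on $\varphi_{Z^+}(Q)$. These facts give
$$a_i\ge d,\qquad b_i\ge d,\qquad a_i+b_i+nc_i=2d. \tag{6}$$

**Step 4: a linear system independent of the points.**

Fix the vector $y=(1,0,\dots,0)$, and let $P\subset G$ be its stabilizer. For general $Z$ of size $s$ or $s+1$, put
$$\widetilde M_Z=\{\varphi_Z(Q)(y,\cdot):Q\in R_Z\}\subseteq\bigoplus_{i=1}^e S_{b_i}\otimes{\det}^{c_i}.$$
These spaces have the following properties.

(i) The first projection is an isomorphism $\widetilde M_Z\to M_Z(y)$. Indeed, if $Q(y,\cdot)=0$, then $Q$ has class zero in $E_Z(y,x)$ for general $x$.

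(ii) Elements of $\widetilde M_Z$ vanish on $Z$. This follows from Step 3 and (3).

(iii) Evaluation at a general point $z$ maps $\widetilde M_Z$ onto $\mathbb C^e$. If $|Z|=s$, its kernel is $\widetilde M_{Z\cup z}$. This follows from the definition of $E_Z(y,z)$.

(iv) If $|Z|=s$ and $z,z'$ are general, then $\widetilde M_Z=\widetilde M_{Z\cup z}+\widetilde M_{Z\cup z'}$. This is the surjectivity of the transition map.

For general $Y$ of size $s+1$ or $s+2$, put $U_Y=\sum_{z\in Y}\widetilde M_{Y-z}$. If $|Y|=s+1$, then (iv) gives
$$U_{Y\cup z'}=\sum_{z\in Y}\big(\widetilde M_Y+\widetilde M_{(Y-z)\cup z'}\big)=\sum_{z\in Y}\widetilde M_{Y-z}=U_Y .$$
By Lemma 4, $U=U_Y$ is independent of $Y$. Therefore $U$ is $P$-stable.

Let $Z^+$ be general of size $s+1$. By (ii) and (iii), the evaluation map $U\to\bigoplus_{z\in Z^+}\mathbb C^e$ is surjective. We claim that
$$\{f\in U:f|_{Z^+}=0\}=\widetilde M_{Z^+}. \tag{7}$$
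The inclusion $\supseteq$ follows from (ii). Conversely, let $f\in U$ vanish on $Z^+$, and write $f=\sum_zf_z$ with $f_z\in\widetilde M_{Z^+-z}$. By (ii), $f_z(z)=f(z)=0$. By (iii), $f_z\in\widetilde M_{Z^+}$. This proves (7).

**Step 5: identifying $U$.**

Put $S'=\mathbb C[x_2,\dots,x_n]$. Under $\mathrm{GL}_{n-1}\subset P$, the module $S_b\otimes\det^c$ is the sum of the irreducible modules $x_1^{b-q}S'_q\otimes\det^c$, for $0\le q\le b$. Their highest weights $(q+c,c,\dots,c)$ determine both $q$ and $c$.

It follows that, for each $c$, the space $U$ is stable under projection onto the summands with $c_i=c$. By (7), so is $\widetilde M_{Z^+}$. For $c\ne0$ the projected element has first component zero, so it is zero by (i). By (iii), all $c_i$ must therefore be $0$. Now (6) gives $a_i=b_i=d$.

Thus $U$ is a $P$-submodule of $S_d\otimes\mathbb C^e$, with $P$ acting trivially on $\mathbb C^e$. Hence
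$$U=\bigoplus_{q=0}^d x_1^{d-q}S'_q\otimes F_q$$
for some subspaces $F_q\subseteq\mathbb C^e$. The operator $x_2\,\partial/\partial x_1$ belongs to the Lie algebra of $P$, so $F_0\subseteq\dots\subseteq F_d$. By (iii), $F_d=\mathbb C^e$.

Let $\mu$ be the least index with $F_\mu=\mathbb C^e$. Choose a nonzero functional $\lambda$ on $\mathbb C^e$ that kills $F_{\mu-1}$, where $F_{-1}=0$. By (iii), there is $f\in\widetilde M_{Z^+}$ with $\lambda(f)\ne0$. The form $\lambda(f)$ lies in $J_\mu(y)$ and vanishes on $Z^+$. By (7),
$$\lambda(f)\otimes\mathbb C^e\subseteq\widetilde M_{Z^+}.$$
Property (i) now forces $e=1$. Then $U=J_\mu(y)$, and assertions 1–3 follow from Step 4. They hold for general $y$ by equivariance. ∎

## 5. The order of vanishing

By Pieri's rule,
$$S_d\otimes S_d=\bigoplus_{i=0}^d\mathbb S_{(2d-i,i)}(S_1).$$
The summands are irreducible and pairwise non-isomorphic. The $i$-th one has highest weight vector $(y_1x_2-y_2x_1)^i(y_1x_1)^{d-i}$, so it consists of symmetric forms exactly when $i$ is even. By the Jacobi–Trudi formula, its dimension is
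$$D_i=N_{2d-i}N_i-N_{2d-i+1}N_{i-1}.$$
See [FH, §6.1 and Appendix A] for these standard facts.

Let $K^\mu$ be the space of $Q\in\operatorname{Sym}^2S_d$ such that $Q(y,\cdot)\in J_\mu(y)$ for all $y$. It is a $G$-submodule. The highest weight vectors show that it is the sum of the summands with $i$ even and $i\ge\mu$. Put $K_Z^\mu=K^\mu\cap\operatorname{Sym}^2V_Z$. In particular, $K_Z=K_Z^1=K_Z^2$.

For general $y$, the map $Q\mapsto Q(y,\cdot)$ on $K_Z^\mu$ has kernel $K^\mu_{Z\cup y}$. Denote its image by $W_Z^\mu(y)$. Then
$$\dim\frac{\operatorname{Sym}^2V_Z}{K^\mu_Z}-\dim\frac{\operatorname{Sym}^2V_{Z\cup y}}{K^\mu_{Z\cup y}}=\dim V_Z-\dim W^\mu_Z(y). \tag{8}$$

**Lemma 7.** In Proposition 6, $\mu$ is even and at least $2$. For general $Z$ with $|Z|\le s$,
$$\dim\frac{\operatorname{Sym}^2V_Z}{K^\mu_Z}=\sum_{i<\mu,\ i\text{ even}}D_i\;-\;|Z|\,N_{\mu-1}. \tag{9}$$

*Proof.* Assertion 2 and (3) give $R_Z\subseteq K^\mu$ for $|Z|\le s+1$. Elements of $R_Z$ vanish on the diagonal, so assertion 3 gives $\mu\ge1$. If $\mu$ were odd, then $K^\mu=K^{\mu+1}$. Assertion 3 would then give $J_\mu(y)\subseteq J_{\mu+1}(y)$, which is false.

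For $|Z|\le s+1$ we have
$$M_Z(y)\subseteq W_Z^\mu(y)\subseteq V_Z\cap J_\mu(y).$$
By assertion 1, the last space has dimension $N_d-N_{\mu-1}-|Z|$. By assertion 2, the three spaces coincide when $|Z|=s+1$. Deleting a point raises $\dim M_Z(y)$ by at least one, since $e(j)\ge1$. So the three spaces also coincide for smaller $Z$.

Thus the right side of (8) equals $N_{\mu-1}$ throughout this range. Summing from $Z=\emptyset$ gives (9). ∎

The next lemma is purely numerical. It will exclude $\mu\ge4$. Put
$$\beta=\sqrt{5N_{2d}} .$$

**Lemma 8.** For all but finitely many pairs $(n,d)$ with $n\ge4$ and $d\ge2$:

(a) $N_{2d}>nN_d$, and $\ \tfrac32\sqrt{2N_{2d}}+3n\le\beta\le N_d-N_{d-1}$.

(b) If $\mu$ is even, $4\le\mu\le d$ and $N_{\mu-1}\le\beta$, then
$$\sum_{i<\mu,\ i\text{ even}}D_i-N_dN_{\mu-1}>\beta^2/2 .$$

*Proof.* Put $m=n-1\ge3$ and $h_i=N_i-N_{i-1}=\binom{m-1+i}{i}$. Any infinite set of pairs contains a sequence of distinct pairs along which each of $m$ and $d$ is either constant or tends to infinity. It suffices to prove the claims eventually along each such sequence.

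(a) The ratio $N_{2d}/N_d=\prod_{l=1}^m\frac{2d+l}{d+l}$ increases with $d$. It is therefore at least $N_4/N_2>n^2/12$, so
$$nN_d/N_{2d}<12/n. \tag{10}$$
For fixed $n$, the left side of (10) tends to $n/2^{n-1}\le\frac12$. Together these prove the first inequality.

Since $N_{2d}\ge n^4/24$ and $N_{2d}\to\infty$, we have $n=o(\sqrt{N_{2d}})$. This proves the second inequality, because $\frac32\sqrt2<\sqrt5$.

For the third, put $\kappa(m,d)=h_d^2/N_{2d}$. It increases with $m$, because
$$\frac{\kappa(m+1,d)}{\kappa(m,d)}=\frac{(1+d/m)^2}{1+2d/(m+1)}>1 .$$
For fixed $m$ it has order $d^{m-2}$. So if $d\to\infty$, then $\kappa(m,d)\ge\kappa(3,d)\to\infty$. If $d$ is fixed, then $\kappa\to\binom{2d}d\ge6$. In either case $\kappa\ge5$ eventually.

(b) The expression to be bounded is
$$\sum_{i<\mu,\ i\text{ even}}\big(D_i-N_d(h_i+h_{i+1})\big).$$
The term $i=0$ is $N_{2d}-nN_d>0$. Direct calculation gives
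$$D_i=N_{2d-i}\,h_i\,\frac{2d-2i+1}{2d-i+1},$$
and hence
$$\eta_i:=\frac{D_i}{N_d(h_i+h_{i+1})}=\frac{N_{2d-i}}{N_d}\cdot\frac{2d-2i+1}{2d-i+1}\cdot\frac{i+1}{2i+m+1}. \tag{11}$$

We claim that eventually $\eta_i\ge2$ for all $i$ with $2\le i\le d-2$ and $N_{i+1}\le\beta$. For such $i$, the last factor in (11) is at least $\frac3{m+5}\ge\frac1{m+2}$.

Suppose first that $m$ is fixed. Then $N_{i+1}\le\beta$ gives $i=O(\sqrt d)$. So, uniformly in $i$,
$$\eta_i\ge(1-o(1))\,\frac{3\cdot2^m}{m+5}\ge3-o(1).$$

Now suppose $m\to\infty$. Put $v=d-i\ge2$. The first factor in (11) is $\prod_{l=1}^v\big(1+\frac m{d+l}\big)$.

*Case $i\le d/2$.* This product is at least $\binom v2\frac{m^2}{4d^2}\ge\frac{m^2}{64}$. The middle factor in (11) is at least $\frac12$. Hence $\eta_i\ge\frac{m^2}{128(m+2)}\to\infty$.

*Case $i>d/2$.* The term $l=1$ of the product is at least $\frac{m+2}{d+1}$. For $l\ge2$ we use $1+\frac m{d+l}\ge\big(1+\frac m{i+l}\big)^{1/2}$. The middle factor in (11) is at least $\frac1{d+1}$. Hence
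$$\eta_i\ge\frac{(N_d/N_{i+1})^{1/2}}{(d+1)^2}.$$
If $d$ is fixed, this tends to infinity because $N_d/N_{i+1}\ge1+m/d$. If $d\to\infty$, then for $m\ge11$,
$$N_d/N_{i+1}\ge h_d/\beta\ge\sqrt{\kappa(11,d)/5}.$$
The right side has order $d^{9/2}$, so again $\eta_i\to\infty$. This proves the claim.

By the claim, the sum is at least $D_2/2$. Finally,
$$\frac{D_2}{N_{2d}}=\frac{m(m+1)\,d(2d-3)}{(2d+m)(2d+m-1)}.$$
This tends to $m(m+1)/2\ge6$ if $m$ is fixed, to $d(2d-3)\ge20$ if $d\ge4$ is fixed, and to infinity if both grow. So eventually $D_2/2>\frac52N_{2d}=\beta^2/2$. ∎

## 6. Proofs of the main results

### Proof of Theorem 3

Assume that $(n,d)$ satisfies Lemma 8, and put $k=n-2\ge2$. Consider depths $j\le t_0/k+3k$. By (2) and Lemma 8(a),
$$t_0+j+1\le\beta\le N_d-N_{d-1}. \tag{12}$$
So all these depths exist, and they satisfy $\sigma-j\ge N_{d-1}$.

**Finding constant increments.** Let $u(j)=t_0+j-w(j)$ be the codimension of $M_Z(y)$ in $V_Z$. Then
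$$u(0)\le t_0,\qquad u(j)=u(j-1)-(e(j)-1)\ge0 .$$
In particular, $u$ is nonincreasing.

Let $L\ge0$ be maximal such that $e(k),\dots,e(k+L-1)$ all exceed $k$. Then
$$0\le u(k+l-1)\le t_0-kl\qquad(1\le l\le L). \tag{13}$$
So $L\le t_0/k$, and $e(k+L)\le k$.

Lemma 5 now applies at depth $k+L$. The $2k+1$ numbers $e(k+L),\dots,e(3k+L)$ are nonincreasing and lie in $\{1,\dots,k\}$. Hence three consecutive ones are equal. That is,
$$e(j-2)=e(j-1)=e(j)\le k\quad\text{for some $j$ with }k+L+2\le j\le3k+L .$$
The transition maps between these depths are surjective, so they are isomorphisms. Thus Proposition 6 applies with $s=\sigma-j$. Put
$$t_1=N_d-s=t_0+j\le(1+1/k)\,t_0+3k. \tag{14}$$

**The order $\mu$ equals $2$.** By assertion 1 of Proposition 6 and (12), we have $N_{\mu-1}\le t_1\le\beta$. For $|Z|=s$, the left side of (9) is at most $\binom{t_1+1}2\le\beta^2/2$. Since $s\le N_d$, Lemma 8(b) excludes $\mu\ge4$. So $\mu=2$, and (9) becomes
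$$\dim V_Z^2=N_{2d}-n|Z|\qquad\text{whenever }\dim V_Z\ge t_1. \tag{15}$$

**Lower bound for $t_0$.** Let $r(t)=\dim V_Z^2$ for general $Z$ with $\dim V_Z=t$. Then
$$r(t_0-1)=\binom{t_0}2,\qquad r(t_1)=\frac{T^2}2+nt_1 .$$
Apply (8) with $\mu=2$. Since $M_Z(y)\subseteq W_Z^2(y)$, it gives
$$r(t_0+i)-r(t_0+i-1)\le u(i)\qquad(0\le i\le j).$$

Sum these inequalities. The $L$ indices covered by (13) contribute at most
$$\sum_{l=1}^L(t_0-kl)\le Lt_0-\frac{kL^2}2\le\frac{t_0^2}{2k}.$$
There are at most $3k+1$ other indices, and each contributes at most $t_0$. Therefore
$$T^2\le2r(t_1)\le\Big(1+\frac1k\Big)t_0^2+(6k+1)t_0\le\Big(1+\frac1k\Big)(t_0+3k)^2 .$$
It follows that
$$t_0-1\ \ge\ \sqrt{\tfrac{n-2}{n-1}}\;T-3n. \tag{16}$$
Multiplication is injective for $t\le t_0-1$, so this proves (a).

**Upper bound for $t_1$.** Since $r$ is nondecreasing, (14) gives
$$t_0(t_0-1)\le T^2+2nt_1\le T^2+3nt_0+6n^2 .$$
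Hence $(t_0-2n)^2\le T^2+10n^2$, and so $t_0\le T+6n$. By (14),
$$t_1\le\tfrac{n-1}{n-2}\,T+12n .$$
Together with (15), this proves (b). ∎

### Proof of Theorem 1

We follow [S]. Real tuples are Zariski dense, so there is a general tuple $Z$ consisting of $\sigma+1$ real points. Choose a real basis $q_1,\dots,q_{t_0-1}$ of $V_Z$, and put $f=\sum_i q_i^2$.

Suppose $f=\sum_{l=1}^pg_l^2$ with real forms $g_l$ of degree $d$. Since $f$ vanishes on $Z$, every $g_l$ lies in $V_Z$. Since $K_Z=0$, we get
$$\sum_lg_l\otimes g_l=\sum_iq_i\otimes q_i .$$
The right side has rank $t_0-1$, so $p\ge t_0-1$. Now apply (16). ∎

### Proof of Corollary 2

The upper bounds come from (1).

For (a), inequality (10) gives $T^2\ge(1-12/n)\,2N_{2d}$. Also $n/\sqrt{N_{2d}}=O(1/n)$ uniformly in $d\ge2$, because $N_{2d}\ge n^4/24$. Theorem 1 now gives the lower bound. The finitely many exceptional pairs are absorbed by enlarging $C$.

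For (b), fix $n$. Then $N_i\sim i^{n-1}/(n-1)!$, so $T\sim c_nd^{(n-1)/2}$. Theorem 1 gives the claim. ∎

**Remark.** The number $\sigma+1$ is the *quadratic persistence* $\operatorname{qp}$ of the Veronese variety $\nu_d(\mathbb P^{n-1})$, introduced in [BSSV]. Computing it for $n\ge4$ is listed as open in [BW]. The proof above shows that, for all but finitely many $(n,d)$ with $n\ge4$ and $d\ge2$,
$$\sqrt{\tfrac{n-2}{n-1}}\;T-3n\ \le\ N_d-\operatorname{qp}\ \le\ T+6n .$$
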